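\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\fP}{\mathfrak P}
\newcommand{\dens}{\mathbf d}
\DeclareMathOperator{\Tr}{Tr}

\title[Prime divisors of higher order recurrence sequences]{Prime divisors and composite terms of higher order recurrence sequences with non-generic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-variable Artin conjecture is the case of order two of a general expectation: a positive proportion of the primes should divide some term of any non-degenerate linear recurrence sequence. In higher order, Roskam and J\"arviniemi obtained conditional results when the Galois group is the full symmetric group. We prove the expected lower bound unconditionally for every non-degenerate sequence whose characteristic polynomial is irreducible of large prime degree, whatever its Galois group and whatever multiplicative relations hold among its roots. The same is true when the degree is a bounded multiple of a large prime, and when the degree is large and the polynomial has boundedly many factors modulo a single unramified prime. For all these sequences we also prove that almost all terms are composite, which is the analogue of Hooley's problem on $2^n+5$. The proofs combine an interpolation determinant with the sum-product method. Finally, under the extended Riemann hypothesis, we treat irreducible polynomials of degree twice any prime whose root ratios are multiplicatively independent.
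\end{abstract}

\maketitle

\section{Introduction}

This article is about the primes which divide a recurrence sequence of order greater than two. The subject grew out of Artin's conjecture on primitive roots, whose two-variable form asks how often $b$ is a power of $a$ modulo $p$, that is, how many primes divide some term of the binary recurrence $a^n-b$. Stephens \cite{St} and Moree and Stevenhagen \cite{MoSt} obtained a positive density by the method of Hooley \cite{Ho}, assuming the Riemann hypothesis for Dedekind zeta functions (ERH). Murty, S\'eguin and Stewart \cite{MSS} found $\gg\log x$ such primes up to $x$ unconditionally. Proofs of ERH have recently been announced \cite{OAI,Alt}, and they would settle the binary problem. The known arguments under ERH do not settle the problem in higher order.

By a \emph{recurrence sequence of order $d$} we mean a sequence of integers
\begin{equation}\label{eq:u}
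u_n=a_1\alpha_1^n+\cdots+a_d\alpha_d^n\qquad(n\ge0),
\end{equation}
where the $a_i$ are non-zero, the $\alpha_i$ are distinct and non-zero, and $f=\prod(X-\alpha_i)$ lies in $\Z[X]$. It is \emph{non-degenerate} if no $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. Let $K$ be the splitting field of $f$, and regard $G=\operatorname{Gal}(K/\Q)$ as a group of permutations of the roots. For every non-degenerate sequence of order at least two one expects that
\begin{equation}\label{eq:goal}
\#\{p\le x \text{ prime}: p\mid u_n\text{ for some }n\}\gg\frac{x}{\log x}.
\end{equation}
Roskam \cite{Ro} and J\"arviniemi \cite{Ja} proved this conditionally in the generic case $G=S_d$. Our main result is unconditional, and it allows $G$ to be as small as a cyclic group.

\begin{theorem}\label{thm:main}
For each positive integer $s$ there is a number $d_0(s)$ with the following property. Let $\{u_n\}$ be a non-degenerate recurrence sequence of order $d\ge d_0(s)$. Suppose that either
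\begin{enumerate}
\item[(i)] $f$ is irreducible and $d/s$ is a prime, or
\item[(ii)] $f$ has at most $s$ irreducible factors modulo some prime which does not divide its discriminant.
\end{enumerate}
Then \eqref{eq:goal} holds, and $|u_n|$ is composite for all $n$ outside a set of density zero.
\end{theorem}

This follows from two more precise statements. Let $c$ be a small positive absolute constant, to be fixed in section \ref{sec:div}. Call a permutation \emph{admissible} if, for some prime power $\ell$, the number of its cycles of length divisible by $\ell$ is at least $1$ and at most $c(\log\ell)^c$. Say that a prime $p$ \emph{belongs to} $\sigma\in G$ if it is unramified in $K$ and its Frobenius class contains $\sigma$.

\begin{theorem}\label{thm:div}
Let $\{u_n\}$ be a non-degenerate recurrence sequence and let $\sigma\in G$ be admissible. For all but $O(\sqrt x)$ of the primes $p\le x$ belonging to $\sigma$, the sequence takes every value modulo $p$.
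\end{theorem}

\begin{theorem}\label{thm:comp}
Let $\{u_n\}$ be a non-degenerate recurrence sequence and suppose that $G$ contains an admissible element. For every $k$, the integers $n$ for which $u_n$ has at most $k$ distinct prime factors have density zero.
\end{theorem}

These theorems say nothing when the order is small. There we use the two-variable problem itself, and we keep ERH as a stated hypothesis.

\begin{theorem}\label{thm:erh}
Assume ERH. Let $\{u_n\}$ be a recurrence sequence of order $d\ge3$ for which $\alpha_1/\alpha_d,\dots,\alpha_{d-1}/\alpha_d$ are multiplicatively independent. If $\sigma\in G$ has exactly two cycles, counting fixed points, then the primes which belong to $\sigma$ and divide no term have density zero.
\end{theorem}

\begin{corollary}\label{cor:erh}
Assume ERH, and let $\{u_n\}$ be as in Theorem \ref{thm:erh}. Then \eqref{eq:goal} holds if $f$ is irreducible and $d$ is twice a prime. It also holds if $f$ is irreducible modulo some prime, unless $d$ lies in a certain finite set of odd numbers.
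\end{corollary}

We do not prove \eqref{eq:goal} for all sequences; section \ref{sec:rem} describes what is left. Section \ref{sec:rec} reviews earlier work and deduces Theorem \ref{thm:main} and Corollary \ref{cor:erh} from the other results. After the preparations of sections \ref{sec:prelim} and \ref{sec:exp}, we prove Theorem \ref{thm:div} in section \ref{sec:div} and Theorem \ref{thm:comp} in section \ref{sec:comp}. Theorem \ref{thm:erh} is proved in section \ref{sec:erh}.

\section{Prime divisors of recurrence sequences of higher order}\label{sec:rec}

P\'olya \cite{Po} proved that a non-degenerate sequence of order at least two has infinitely many prime divisors. Shparlinski \cite{Sh} showed that its first $N$ terms involve $\gg N/\log N$ primes, which gives the lower bound $\log x/\log\log x$ for the left side of \eqref{eq:goal}. In the binary case $N/\log N$ was improved to $N$ in \cite{MSS}.

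Roskam \cite{Ro} considered the primes modulo which $f$ is irreducible. If a root has nearly maximal order in $\F_{p^d}^*$, then Gauss sums show that $p$ divides a term. This requires a generalization of Artin's conjecture which is not known to follow from ERH. J\"arviniemi \cite{Ja} proved \eqref{eq:goal} for $G=S_d$ under ERH alone. Theorem \ref{thm:div} shows that for large $d$ Roskam's primes can be used with no hypothesis.

The question of composite terms goes back to Hooley \cite{Ho2}. J\"arviniemi and Ter\"av\"ainen \cite{JT} proved that almost all numbers $a^n-b$ are composite, assuming both a Riemann hypothesis and a form of the pair correlation conjecture.

The difficulty in all these problems is to bound multiplicative orders from below. The classical argument shows that the order of a fixed algebraic number is usually at least about $\sqrt p$. Counting multiplicative relations among its conjugates does better, but still gives less than $p$, whereas a sequence needs about $p$ terms before it can be expected to vanish modulo $p$. Proposition \ref{prop:order} gives a power of $p$ whose exponent is proportional to the number of independent conjugates. When that number is large, the small power saved by the sum-product method is enough to detect a zero.

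\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (i), $G$ is transitive, so it has an element of prime order $d/s$. This element has between $1$ and $s$ cycles of length $d/s$. In case (ii), Dedekind's theorem gives an element with at most $s$ cycles. One of them has length at least $d/s$, and the largest prime power dividing this length tends to infinity with $d$. In both cases the element is admissible once $d$ is large in terms of $s$. Now apply Theorems \ref{thm:div} and \ref{thm:comp} and the Chebotarev density theorem. Only finitely many $u_n$ vanish, by the Skolem--Mahler--Lech theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:erh}]
Suppose that $G$ is transitive of degree $2l$ with $l$ prime. If $l$ is odd, a Sylow $l$-subgroup has two orbits of length $l$. It is not the union of two proper subgroups, so one of its elements acts non-trivially on both orbits and has two cycles. If $l=2$, a Sylow $2$-subgroup is transitive, and an involution in its centre has two cycles. So Theorem \ref{thm:erh} applies.

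If $f$ is irreducible modulo a prime, then $G$ contains a $d$-cycle. For even $d$ its square has two cycles. For large odd $d$ we use Theorem \ref{thm:main}(ii) with $s=1$.
\end{proof}

The conclusions of Theorem \ref{thm:main} also hold for all $d$ outside a set of density zero if $f$ is irreducible and $G$ is nilpotent, for instance abelian. Indeed, the centre of $G$ then contains an element of order $\operatorname{rad}(d)$, and all its cycles have this length. For almost all $d$ we have $d/\operatorname{rad}(d)\le\log\log\log d$ and $d$ has a prime factor exceeding $\log d$, so this element is admissible.

We end the section with some notation. The coefficients in \eqref{eq:u} lie in $K$, and $G$ permutes the pairs $(a_i,\alpha_i)$. For $\sigma\in G$, $\xi\in K^*$ and $h=\sum h_jX^j\in\Z[X]$, put $\xi^{h(\sigma)}=\prod(\sigma^j\xi)^{h_j}$. If $\fP$ is an unramified prime of $K$ above $p$ with Frobenius element $\sigma$, and $\xi$ is a unit at $\fP$, then
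\begin{equation}\label{eq:frob}
\xi^{h(\sigma)}\equiv\xi^{h(p)}\pmod\fP .
\end{equation}
We write $\Phi_e$ for the $e$-th cyclotomic polynomial.

\section{Preliminaries for the proof of Theorem \ref{thm:div}}\label{sec:prelim}

We need the following special case of Philippon's zero estimate \cite{Ph}; see also \cite[Chapter 5]{Wa}.

\begin{proposition}\label{prop:zero}
Let $\Sigma$ be a finite subset of $(\mathbb C^*)^g$ containing the identity. Suppose that the quotient of any two distinct points of $\Sigma$ has multiplicatively independent coordinates. If a non-zero polynomial of degree at most $L\ge1$ in each variable vanishes at every product of $g$ points of $\Sigma$, then $|\Sigma|\le c_1L^g$, where $c_1$ depends only on $g$.
\end{proposition}

The next result is the arithmetic input to our theorems. Its proof uses an interpolation determinant in the sense of Laurent. Making many primes divide a single determinant is also the principle behind the work of Jaswal \cite{Jas}, following Matsusaka and Bachmann, on Fermat quotients.

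\begin{proposition}\label{prop:order}
Let $\sigma\in G$, let $e\ge1$ and put $g=\varphi(e)$. Suppose that $\beta\in K^*$ is not a root of unity and that $\beta^{\Phi_e(\sigma)}=1$. For $Y\ge1$, there are $O(Y^2)$ unramified primes $\fP$ with Frobenius element $\sigma$ at which $\beta$ is a unit of multiplicative order at most $Y^g$. The implied constant depends only on $K$, $e$ and $\beta$.
\end{proposition}

\begin{proof}
If $\Phi_e$ does not divide $h\in\Z[X]$, then the ideal $(h,\Phi_e)$ contains a non-zero integer. Hence
\begin{equation}\label{eq:free}
\beta^{h(\sigma)}\ne1\qquad\text{whenever }\Phi_e\nmid h .
\end{equation}
Let $B(T)$ be the set of polynomials of degree less than $g$ with integer coefficients in $[0,T]$. For $\mu\in\Z[X]$ put
\[
P(\mu)=\bigl(\beta^{\mu(\sigma)},\ \sigma\beta^{\mu(\sigma)},\ \dots,\ \sigma^{g-1}\beta^{\mu(\sigma)}\bigr).
\]
The monomial whose exponents are the coefficients of $\nu$ takes the value $\beta^{(\mu\nu)(\sigma)}$ at $P(\mu)$. By \eqref{eq:free}, the coordinates of $P(\mu)$ are multiplicatively independent if $\mu$ is non-zero and of degree less than $g$.

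Put $L=\lceil2Y\rceil$ and $n=(L+1)^g$, so that $n\ge2Y^g$. Fix a positive integer $c_2$ with $c_2^g>c_1$. Proposition \ref{prop:zero}, with $\Sigma=P(B(c_2L))$, shows that the $n$ columns of the matrix
\[
\bigl(\beta^{(\mu\nu)(\sigma)}\bigr)_{\mu\in B(gc_2L),\ \nu\in B(L)}
\]
are linearly independent. Let $\Delta$ be a non-zero $n\times n$ minor.

Each entry is a product of at most $T=g^3c_2L^2$ conjugates of $\beta$. Let $b$ be a positive integer for which $b\beta$ is integral. Then $b^{nT}\Delta$ is a non-zero algebraic integer, and
\[
\log\bigl|N_{K/\Q}(b^{nT}\Delta)\bigr|\ll nT+n\log n\ll nY^2 .
\]

Now let $\fP\nmid b$ be one of the primes to be counted. By \eqref{eq:frob}, the row indexed by $\mu$ is determined modulo $\fP$ by the residue of $\beta^{\mu(p)}$. So at most $Y^g\le n/2$ rows are distinct modulo $\fP$. On subtracting congruent rows we find that $\operatorname{ord}_\fP\Delta\ge n/2$. Comparison with the bound for the norm completes the proof.
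\end{proof}

We use three standard facts from additive combinatorics, all of which are in \cite[Chapters 2 and 6]{TV}.

\begin{proposition}\label{prop:add}
Let $\Lambda,A,V$ be finite non-empty subsets of an abelian group and let $Z\ge2$.
\begin{enumerate}
\item[(a)] (Balog--Szemer\'edi--Gowers) If $y_1-y_2=y_3-y_4$ has at least $|\Lambda|^3/Z$ solutions in $\Lambda$, then some $A'\subseteq\Lambda$ satisfies $|A'|\ge Z^{-O(1)}|\Lambda|$ and $|A'+A'|\le Z^{O(1)}|A'|$, with absolute implied constants.
\item[(b)] (Pl\"unnecke--Ruzsa) If $|A+A|\le Z|A|$, then every $k$-fold sumset $A\pm\cdots\pm A$ has at most $Z^k|A|$ elements.
\item[(c)] (Ruzsa) The set $V$ is covered by at most $|V+A|/|A|$ translates of $A-A$.
\end{enumerate}
\end{proposition}

Given a subset $\mathcal X$ of a ring, we say that an element has \emph{length} at most $m$ over $\mathcal X$ if it is the value of an expression formed from at most $m$ occurrences of elements of $\mathcal X$ by addition, subtraction and multiplication. The following argument is adapted from Glibichuk and Konyagin \cite{GK}.

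\begin{proposition}\label{prop:gen}
For every non-empty $V\subseteq\F_q$ there is $z\in\F_q$ with
\begin{equation}\label{eq:dil}
|V+zV|\ge\frac{q|V|^2}{q+|V|^2}\ge\frac12\min(q,|V|^2).
\end{equation}
Further, let $0<\theta\le1$, and suppose that $\mathcal X\subseteq\F_q$ lies in no proper subfield and has at least $\max(4,q^\theta)$ elements. Then every element of $\F_q$ has length at most $(2/\theta)^{C_1}$ over $\mathcal X$, where $C_1$ is absolute.
\end{proposition}

\begin{proof}
The equation $v_1+zv_2=v_3+zv_4$ has at most $q|V|^2+|V|^4$ solutions with $z\in\F_q$ and $v_i\in V$. Choosing the $z$ with the fewest solutions and applying the Cauchy--Schwarz inequality, we obtain \eqref{eq:dil}.

Now let $V\supseteq\mathcal X$, and let $\mathcal R$ be the set of quotients $(v_1-v_2)/(v_3-v_4)$ with $v_i\in V$ and $v_3\neq v_4$. We claim that \eqref{eq:dil} holds for some $z$ of the form $r$, $r+1$ or $vr$, with $r\in\mathcal R$ and $v\in V$. This is clear if $\mathcal R=\F_q$. Suppose that $\mathcal R\ne\F_q$. The maps $r\mapsto r+1$ and $r\mapsto vr$, for $v\in V\setminus\{0\}$, generate a group containing all translations, because $V$ generates $\F_q$ as a ring. So $\mathcal R$ is not stable under all these maps, and some $z$ of the stated form lies outside $\mathcal R$. For this $z$ we have $|V+zV|=|V|^2$, and the claim follows.

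Multiplying $V+zV$ by the denominator $v_3-v_4$ of $r$ gives elements of length at most $8$ over $V$. Let $V'$ be the set of all elements of length at most $8$ over $V$. If $|V|^2\le q$, then $|V'|\ge|V|^2/2\ge|V|^{3/2}$. If $|V|^2>q$, then $|V'|>q/2$ and so $V'+V'=\F_q$. Starting from $V=\mathcal X$, we reach the second case after $O(\log(2/\theta))$ steps.
\end{proof}

\section{An estimate for exponential sums}\label{sec:exp}

Estimates of the following kind are due to Bourgain, Glibichuk and Konyagin \cite{BGK} for prime fields, to Bourgain and Chang \cite{BC} for finite fields, and to Bourgain \cite{Bo} for finite rings. We need to know how the estimate depends on its parameters, so we give a proof by their method. In this section all implied constants are absolute.

\begin{proposition}\label{prop:exp}
There is an absolute constant $C\ge 1$ with the following property. Let $e,t$ be positive integers and let $0<\kappa\le1$ satisfy
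\begin{equation}\label{eq:hyp}
\kappa e\ge\exp\bigl((2t/\kappa)^C\bigr).
\end{equation}
Let $q=p^e$ with $p$ prime, and let $\gamma_1,\dots,\gamma_t\in\F_q^*$. Suppose that each $\gamma_j$ has order at least $q^\kappa$, and that so does each $\gamma_j^{p^a}/\gamma_k$ with $0\le a<e$ and $(j,a)\ne(k,0)$. Let $H$ be the group generated by $(\gamma_1,\dots,\gamma_t)$ in the ring $R=\F_q^t$, and put
\[
S(y)=\frac1{|H|}\sum_{h\in H}\exp\Bigl(\frac{2\pi i}{p}\Tr_{\F_q/\F_p}(y_1h_1+\cdots+y_th_t)\Bigr).
\]
Then $|S(y)|<p^{-2}$ for every non-zero $y\in R$.
\end{proposition}

\begin{proof}
Let $C_2$ be a large absolute constant, and put
\[
Q=q^\kappa,\qquad m_0=(4/\kappa)^{C_1},\qquad m=3tm_0,\qquad
J=\lceil8C_2mt^2/\kappa\rceil,\qquad Z=q^{t/J}p^{3\cdot2^J}.
\]
Since $J\le(2t/\kappa)^{O(1)}$, condition \eqref{eq:hyp} with $C$ large in terms of $C_2$ gives
\begin{equation}\label{eq:Z}
Z^{C_2m}<Q^{1/(2t)} .
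\end{equation}
The implied constants in the rest of the proof do not depend on $C_2$. Suppose that $|S(y_0)|\ge p^{-2}$ for some $y_0\ne0$.

\smallskip
\emph{Step 1: a set with small doubling.} Put $\eta_j=p^{1-3\cdot2^j}$ and $\Lambda_j=\{y\in R:|S(y)|\ge\eta_j\}$. These sets increase with $j$ and are stable under multiplication by $H$. They contain $y_0H$, so they have at least $Q$ elements. As $|R|=q^t$, there is $0\le j<J$ with $|\Lambda_{j+1}|\le q^{t/J}|\Lambda_j|$. Write $\Lambda=\Lambda_j$. Expanding $S$ and applying the Cauchy--Schwarz inequality to the sum over $H$, we get
\[
\eta_j^2|\Lambda|^2\le\Bigl(\sum_{y\in\Lambda}|S(y)|\Bigr)^2\le\sum_{y,y'\in\Lambda}|S(y-y')| .
\]
Since $\eta_j^2\ge2\eta_{j+1}$ and $\eta_{j+1}\ge1/Z$, at least $|\Lambda|^2/Z$ pairs have their difference in $\Lambda_{j+1}$. Hence $y_1-y_2=y_3-y_4$ has at least $|\Lambda|^3/Z^3$ solutions in $\Lambda$. Proposition \ref{prop:add}(a) gives $A\subseteq\Lambda$ with
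\[
\delta:=|A|/|\Lambda|\ge Z^{-O(1)},\qquad|A+A|\le Z^{O(1)}|A| .
\]

\smallskip
\emph{Step 2: multipliers which nearly preserve it.} Put $U=A-A$. For $\xi\in R$, let $N(\xi)$ be the least number of translates of $U$ which cover $\xi U$. By Proposition \ref{prop:add}(b) and (c), $U+U$ is covered by $Z^{O(1)}$ translates of $U$. Therefore
\begin{equation}\label{eq:sub}
N(\xi\xi')\le N(\xi)N(\xi'),\qquad N(\xi\pm\xi')\le Z^{O(1)}N(\xi)N(\xi').
\end{equation}
The sets $hA$ with $h\in H$ all lie in $\Lambda$. By the Cauchy--Schwarz inequality, the mean of $|A\cap hA|$ over $H$ is at least $\delta|A|$. So the set
\[
H'=\{h\in H:|A\cap hA|\ge\delta|A|/2\},
\]
which contains $1$, satisfies
\begin{equation}\label{eq:dense}
|H'|\ge\delta|H|/2\ge Q^{-1/2}|H| .
\end{equation}
For $h\in H'$ we have $|hU+(A\cap hA)|\le|U+A|\le Z^{O(1)}|A\cap hA|$, and Proposition \ref{prop:add}(c) gives $N(h)\le Z^{O(1)}$. By \eqref{eq:sub}, an element $\xi$ of length at most $m$ over $H'$ has $N(\xi)\le Z^{O(m)}$.

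\smallskip
\emph{Step 3: generating the coordinate axes.} Let $\pi_i:R\to\F_q$ be the $i$-th projection, and let $R_i$ be the $i$-th coordinate axis. For $(k,a)\ne(i,0)$, the subgroup of $H$ defined by $h_i=h_k^{p^a}$ has index at least $Q$. By \eqref{eq:dense},
\begin{equation}\label{eq:not}
\text{no such subgroup contains }H'.
\end{equation}
In particular $\pi_i(H')$ lies in no proper subfield. It has at least $Q^{1/2}\ge4$ elements, again by \eqref{eq:dense}. Let $W$ be the set of elements of length at most $m_0$ over $H'$. Proposition \ref{prop:gen} shows that $\pi_i(W)=\F_q$ for every $i$.

For $i\ne k$ we claim that some $\xi$ of length at most $3m_0$ has $\xi_k=0$ and $\xi_i\ne0$. Suppose not. On considering the elements $w-w'$, $w+w'-w''$ and $ww'-w''$ with $w,w',w''\in W$, we see that $w_k\mapsto w_i$ is a well-defined ring endomorphism of $\F_q$ which fixes $1$. It is therefore a power of the Frobenius map, contrary to \eqref{eq:not}.

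Now multiply these elements $\xi$ for all $k\ne i$, and then multiply by a suitable element of $W$. We find that every element of $R_i$ has length at most $m$. Thus
\begin{equation}\label{eq:axis}
N(\xi)\le Z^{O(m)}\qquad(\xi\in R_i,\ 1\le i\le t).
\end{equation}

\smallskip
\emph{Step 4: the contradiction.} Since $|U|\ge\delta Q\ge Q^{1/2}$, there is an $i$ for which $V=\pi_i(U)$ has at least $Q^{1/(2t)}$ elements. Take $z$ as in \eqref{eq:dil}, and let $\xi\in R_i$ have $\xi_i=z$. By \eqref{eq:axis}, $U+\xi U$ is covered by $Z^{O(m)}$ translates of $U$. Applying $\pi_i$ gives
\[
\min(q,|V|^2)\le Z^{O(m)}|V| .
\]
By \eqref{eq:Z} the minimum must be $q$. So $|V|\ge Z^{-O(m)}q$.

Let $\epsilon\in R_i$ have $\epsilon_i=1$. Then $\epsilon U$ is a subset of $R_i$ with $|V|$ elements. If $A$ meets $n$ cosets of $R_i$, then
\[
n|V|\le|A+\epsilon U|\le N(\epsilon)|A+U|\le Z^{O(m)}|A| .
\]
Hence some coset $y+R_i$ contains at least $Z^{-O(m)}q$ points of $A$, and $|S|\ge1/Z$ at each of them. On the other hand, the orthogonality of characters gives
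\[
\sum_{\xi\in R_i}|S(y+\xi)|^2\le\frac q{|H|^2}\,\#\{(h,h')\in H^2:h_i=h_i'\}\le\frac qQ .
\]
Thus $Q\le Z^{O(m)}$, which contradicts \eqref{eq:Z} when $C_2$ is large.
\end{proof}

\section{The proof of Theorem \ref{thm:div}}\label{sec:div}

From now on, implied constants and the meaning of ``large'' may depend on the sequence. Let $\ell$ be a prime power which witnesses that $\sigma$ is admissible, and let $M$ be the order of $\sigma$.

We begin by choosing the integer $e$. The $\Q$-vector space $K^*\otimes\Q$ is the direct sum, over the divisors $e$ of $M$, of the kernels $V_e$ of $\Phi_e(\sigma)$. Take a root $\alpha$ in a cycle of length divisible by $\ell$. Let $L$ be the least common multiple of those $e$ for which $\alpha$ has a non-zero component in $V_e$. Then $\sigma^L\alpha/\alpha$ is a root of unity, so $\sigma^L\alpha=\alpha$ by non-degeneracy, and $\ell\mid L$. As $\ell$ is a prime power, it divides one of these integers $e$. We fix this $e$ and put $g=\varphi(e)$.

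Let $w$ be the number of roots of unity in $K$, and put
\[
\Psi(X)=w\,\frac{X^M-1}{\Phi_e(X)},\qquad\Gamma=\{\xi^{\Psi(\sigma)}:\xi\in K^*\},\qquad\beta_i=\alpha_i^{\Psi(\sigma)} .
\]
The group $\Gamma$ consists of $w$-th powers, so it is torsion-free. It is stable under $\sigma$ and is annihilated by $\Phi_e(\sigma)$. By \eqref{eq:free}, each element of $\Gamma\setminus\{1\}$ has an orbit of length exactly $e$ under $\sigma$.

The operator $\Psi(\sigma)$ is invertible on $V_e$, so some $\beta_i$ differs from $1$. The map $\alpha_i\mapsto\beta_i$ commutes with $\sigma$, so $\beta_i\ne1$ only if the cycle of $\alpha_i$ has length divisible by $e$, and hence by $\ell$. The set $\{\beta_1,\dots,\beta_d\}\setminus\{1\}$ is therefore a union of $t$ orbits, where
\begin{equation}\label{eq:t}
1\le t\le c(\log\ell)^c\le c(\log e)^c .
\end{equation}
Let $\gamma_1,\dots,\gamma_t$ represent these orbits, and let $\gamma_0=1$.

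We can now fix $c$. By \eqref{eq:t} we have $e\ge\exp(c^{-1/c})$. Also $e/g$ is at most an absolute constant times $\log\log e$. So, if $c$ is a sufficiently small absolute constant,
\begin{equation}\label{eq:g}
g\ge40\qquad\text{and}\qquad g/5\ge\exp\bigl((10te/g)^C\bigr).
\end{equation}

Consider the numbers
\begin{equation}\label{eq:list}
\gamma_j\quad\text{and}\quad\sigma^a\gamma_j/\gamma_k\qquad(1\le j,k\le t,\ 0\le a<e,\ (j,a)\ne(k,0)).
\end{equation}
They lie in $\Gamma\setminus\{1\}$, so none is a root of unity. Call a prime $p$ belonging to $\sigma$ \emph{good} if there is a prime $\fP$ above it, with Frobenius element $\sigma$, at which all the $a_i$ and $\alpha_i$ are units and all the numbers \eqref{eq:list} have order greater than $p^{g/4}$. We fix one such $\fP$ for each good $p$. Proposition \ref{prop:order}, with $Y=x^{1/4}$, shows that all but $O(\sqrt x)$ of the primes $p\le x$ belonging to $\sigma$ are good.

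For $0\le j\le t$ put
\[
v_j(r)=\sum_{i:\ \beta_i=\gamma_j}a_i\alpha_i^r .
\]

\begin{proposition}\label{prop:equi}
Let $p$ be good. Let $r\ge0$ and $b\ge1$ be integers with $v_1(r)\not\equiv0\pmod\fP$ and $\gcd(b,\Phi_e(p))\le p^2$. For each $z\in\F_p$, the density of the integers $m\ge0$ with
\[
u_{r+b\Psi(p)m}\equiv z\pmod p
\]
differs from $1/p$ by at most $1/p^2$.
\end{proposition}

\begin{proof}
Put $q=p^e$. The numbers $\gamma_j$ and $v_j(r)$ are fixed by $\sigma^e$, so their residues lie in $\F_q$. The residue of $v_0(r)$ lies in $\F_p$. By \eqref{eq:frob},
\[
u_{r+b\Psi(p)m}\equiv\sum_{i=1}^da_i\alpha_i^r\beta_i^{bm}
\equiv v_0(r)+\Tr_{\F_q/\F_p}\Bigl(\sum_{j=1}^tv_j(r)\gamma_j^{bm}\Bigr)\pmod\fP .
\]
The orders of the numbers \eqref{eq:list} modulo $\fP$ divide $\Phi_e(p)$. So their $b$-th powers have order at least $p^{g/4-2}\ge p^{g/5}$. By \eqref{eq:g}, Proposition \ref{prop:exp} applies to the residues of $\gamma_1^b,\dots,\gamma_t^b$ with $\kappa=g/(5e)$. Let $y\ne0$ be the residue of $(v_1(r),\dots,v_t(r))$. Detecting the value $z$ by additive characters, we see that the density differs from $1/p$ by at most
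\[
\frac1p\sum_{a\in\F_p^*}|S(ay)|\le\frac1{p^2}.\qedhere
\]
\end{proof}

The $\alpha_i$ are distinct, so $v_1(r)\ne0$ for some $r$ with $0\le r<d$. For every large good prime we may apply Proposition \ref{prop:equi} with this $r$ and with $b=1$. This proves Theorem \ref{thm:div}.

\section{The proof of Theorem \ref{thm:comp}}\label{sec:comp}

As in \cite{JT} we use the second moment method. The obstacle is that the periods of the sequence modulo two primes may have a large common factor. We keep the notation of section \ref{sec:div}, and we use the fact that $X^M=1$ has at most $2M$ solutions modulo any prime power.

Let $0<\eta<1/4$, and let $D(p)$ be the largest divisor of $\Phi_e(p)$ with no prime factor greater than $p^\eta$. For large $x$,
\[
\sum_{x<p\le2x}\log D(p)\le\sum_{\substack{l\le(2x)^\eta\\ l\text{ prime}}}\ \sum_{j\ge1}(\log l)\,\#\{x<p\le2x:l^j\mid\Phi_e(p)\}\ll\eta x,
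\]
with an implied constant independent of $\eta$. Indeed, the terms with $l^j\le\sqrt x$ contribute $O(\eta x)$ by the Brun--Titchmarsh inequality. Each remaining term counts $O(\sqrt x)$ integers and has $j\log l\ll\log x$, so these terms contribute $O(x^{3/4}\log x)$. Hence $D(p)>p$ for only $O(\eta x/\log x)$ primes in $(x,2x]$.

The good primes have positive density. So we may fix $\eta$ small enough that the set $\mathcal P$ of good primes with $D(p)\le p$ satisfies $\sum_{p\in\mathcal P}1/p=\infty$.

For $p\in\mathcal P$, call a prime $p'<p$ \emph{exceptional} if $\gcd(p'^M-1,\Phi_e(p))>p^2$. We claim that each $p$ has only $O(1)$ exceptional primes. For such a $p'$, the greatest common divisor has a factor $m>p$ composed of primes exceeding $p^\eta$. The number $\Phi_e(p)$ has $O(1)$ such prime factors, counted with multiplicity. So there are $O(1)$ possibilities for $m$, and for each of them $X^M\equiv1\pmod m$ has $O(1)$ solutions. Since $p'<m$, the claim follows.

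Write $\dens$ for natural density. For $p\in\mathcal P$ put
\[
E_p=\{n\ge0:p\mid u_n\text{ and }v_1(n)\not\equiv0\ (\mathrm{mod}\ \fP)\}.
\]
This set has period $p^M-1$. The condition $v_1(n)\not\equiv0$ has period $\Psi(p)$, because $v_1(n+\Psi(p))\equiv\gamma_1v_1(n)$. If $\rho_p$ denotes the density of the $n$ which satisfy this condition, then Proposition \ref{prop:equi} with $b=1$ gives
\begin{equation}\label{eq:first}
|\dens(E_p)-\rho_p/p|\le p^{-2}.
\end{equation}

We have $\rho_p\to1$ as $p\to\infty$. To see this, let $\varepsilon>0$. By Szemer\'edi's theorem \cite{Sz} there is $N$ such that any $\varepsilon N$ integers in an interval of length $N$ include an arithmetic progression of $d$ terms. If $v_1$ vanishes modulo $\fP$ on such a progression, with difference $b\le N$, then a Vandermonde determinant shows that $\alpha_i^b\equiv\alpha_j^b$ for some $i\ne j$. By non-degeneracy this is impossible for large $p$, and then $\rho_p\ge1-\varepsilon$.

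Now let $p'<p$ be primes in $\mathcal P$. If $p'$ is not exceptional for $p$, we put $b=p'^M-1$ and split $E_{p'}$ into residue classes modulo $b\Psi(p)$. Each class either misses $E_p$ or satisfies the hypotheses of Proposition \ref{prop:equi}. Thus
\[
\dens(E_p\cap E_{p'})\le\Bigl(\frac1p+\frac1{p^2}\Bigr)\dens(E_{p'}).
\]
If $p'$ is exceptional, we use the bound $\dens(E_p\cap E_{p'})\le2/p$.

Let $X(n)$ be the number of $p\in\mathcal P$ with $p\le y$ and $n\in E_p$, and let $\lambda$ be the sum of $1/p$ over $p\in\mathcal P$ with $p\le y$. The function $X$ is periodic. As $y\to\infty$, its mean is $(1+o(1))\lambda$ by \eqref{eq:first}, and the mean of $X^2$ is at most $\lambda^2+O(\lambda)$. By Chebyshev's inequality, the density of the $n$ with $X(n)\le\lambda/2$ tends to zero. Since $\lambda\to\infty$, and since at least $X(n)$ primes divide $u_n$, Theorem \ref{thm:comp} follows.

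\section{Theorem \ref{thm:erh} via the two-variable Artin problem}\label{sec:erh}

When $\sigma$ has two cycles, the sequence becomes binary along a progression which depends on $p$. The idea of simplifying a recurrence along such a progression is used by J\"arviniemi \cite{Ja}. We need two results, the first of which is Hooley's argument \cite{Ho} in a number field.

\begin{proposition}\label{prop:index}
Assume ERH. Let $F$ be a number field and let $\tau\in F^*$ not be a root of unity. For an integer $z\ge2$, consider the primes of $F$ of degree one modulo which the index of $\langle\tau\rangle$ does not divide $z!$. The rational primes below them have upper density $O(1/z)$.
\end{proposition}

\begin{proof}
Let $\mathfrak p$ be such a prime, of norm $p\le x$. The index is divisible by a prime power $n>z$, so $\mathfrak p$ splits completely in $F(\zeta_n,\tau^{1/n})$. By Kummer theory this field has degree $\gg n^2$. The conditional Chebotarev theorem \cite[Proposition 6 and Th\'eor\`eme 4]{Se} bounds the number of these $\mathfrak p$ by $O(\pi(x)/n^2+\sqrt x\log(nx))$. So the range $n\le\sqrt x/(\log x)^3$ contributes $O(\pi(x)/z)+o(\pi(x))$.

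The range $\sqrt x/(\log x)^3<n\le\sqrt x\log x$ contributes $O(x\log\log x/(\log x)^2)$, by the Brun--Titchmarsh inequality applied to $p\equiv1\pmod n$. For larger $n$, the prime $\mathfrak p$ divides the numerator of $\tau^m-1$ for some $1\le m\le\sqrt x/\log x$. This leaves $O(x/(\log x)^2)$ possibilities.
\end{proof}

The second is the case of tori in Zannier's form of Hilbert's irreducibility theorem \cite[Theorem 1]{Za}.

\begin{proposition}\label{prop:hit}
Let $L$ be a number field and let $\xi_1,\dots,\xi_m\in L^*$ be multiplicatively independent. Let $P\in L[x_1,\dots,x_m,Y]$ have degree $k\ge1$ in $Y$, and suppose that $P(x_1^N,\dots,x_m^N,Y)$ is absolutely irreducible for every $N\ge1$. Then $P(\xi_1^r,\dots,\xi_m^r,Y)$ is irreducible of degree $k$ over $L$ for infinitely many $r\ge0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:erh}]
Let $I$ and $I'$ be the sets of indices in the two cycles, with $d\in I'$. Let $F$ be the fixed field of $\sigma$ and let $M=[K:F]$. The norm $N_{K/F}\alpha_i$ takes one value $\rho$ for $i\in I$ and one value $\rho'$ for $i\in I'$. The quotient $\tau=\rho/\rho'$ is a non-trivial monomial in the ratios $\alpha_i/\alpha_d$, so it is not a root of unity. Put
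\[
A_r=\sum_{i\in I}a_i\alpha_i^r,\qquad B_r=\sum_{i\in I'}a_i\alpha_i^r .
\]
These numbers lie in $F$. If $p$ is large and $\fP$ has Frobenius element $\sigma$, then \eqref{eq:frob} gives
\begin{equation}\label{eq:binary}
u_{r+m(p^M-1)/(p-1)}\equiv\rho'^m(A_r\tau^m+B_r)\pmod\fP .
\end{equation}

Fix $z\ge2$ and put $k=z!$. We apply Proposition \ref{prop:hit}, with $\xi_i=\alpha_i/\alpha_d$, to
\[
P=Y^k\sum_{i\in I}a_ix_i+\sum_{i\in I'}a_ix_i,\qquad\text{where }x_d=1 .
\]
Suppose that $P(x_1^N,\dots,x_{d-1}^N,Y)$ has a non-trivial factorization. Its constant term is non-zero, so neither factor is a monomial. Put $Y=T^N$ and replace $x_i$ by $x_i/T^k$ for $i\in I$. We obtain a factorization of $\sum_{i<d}a_ix_i^N+a_d$ into two Laurent polynomials which are not monomials, and this is impossible for $d\ge3$. So for each number field $L\supseteq K$, some $A_rY^k+B_r$ is irreducible of degree $k$ over $L$.

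Starting from $L_0=K$, choose $r_j$ so that $A_{r_j}Y^k+B_{r_j}$ is irreducible of degree $k$ over $L_{j-1}$. Let $y_j$ be one of its roots, and let $L_j$ be the Galois closure of $L_{j-1}(y_j)$ over $\Q$. An automorphism of $L_{j-1}$ which extends $\sigma$ fixes this polynomial, so a proportion $1/k$ of its extensions to $L_j$ fix $y_j$. Hence a proportion $(1-1/k)^J$ of the extensions of $\sigma$ to $L_J$ fix none of $y_1,\dots,y_J$.

We now apply the Chebotarev density theorem in $L_J$. Outside a set of density at most $(1-1/k)^J$, every prime $p$ belonging to $\sigma$ lies below a prime $\fP$, with Frobenius element $\sigma$, modulo which some $-B_{r_j}/A_{r_j}$ is a $k$-th power in $\F_p^*$. Outside a further set of upper density $O(1/z)$, Proposition \ref{prop:index} shows that every $k$-th power in $\F_p^*$ is a power of $\tau$. For the remaining primes, \eqref{eq:binary} shows that $p$ divides a term. We let $J$ and then $z$ tend to infinity.
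\end{proof}

\section{Concluding remarks}\label{sec:rem}

All our arguments depend on the action of Frobenius on the roots. They give nothing for a sequence with rational roots such as $2^n+3^n+5^n$, and they do not reach cyclic cubic polynomials. Hooley's original question about $2^n+5$ is not answered here. Neither is the conjecture of \cite{MSS} that the first $N$ terms of a binary recurrence have about $N\log N$ distinct prime factors.

The logarithm in the definition of an admissible permutation comes from the repeated squaring in Step 1 of Proposition \ref{prop:exp}. If the right side of \eqref{eq:hyp} could be replaced by a fixed power of $2t/\kappa$, our proof would give \eqref{eq:goal} for all non-degenerate sequences with irreducible $f$, for a set of orders $d$ of positive density.

\end{document}
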